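\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{microtype}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\stealth}{\operatorname{stealth}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Maximal stealthiness from the maximum principle]{Maximal stealthiness in $8$ and $24$ dimensions\\from the maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

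\begin{document}

\begin{abstract}
Cohen, Cohn, and Viazovska proved that the $E_8$ and Leech lattice processes uniquely maximize the stealth radius among isometry-invariant, locally square-integrable point processes of intensity~$1$ in their dimensions. We give a short proof that does not use the auxiliary functions from sphere packing. Instead, we apply the maximum principle to a quotient of theta functions. The same argument reproves the optimality of both lattices as sphere packings.
\end{abstract}

\maketitle

\section{Introduction}

A particle configuration is stealthy if its diffraction pattern has a hole around the origin, so that it does not scatter long waves \cite{TZS}. The radius of this hole, measured at unit particle density, is the stealth radius. For a lattice it is the minimal length in the dual lattice, and so maximizing it among lattices is equivalent to the lattice sphere packing problem. General stealthy configurations are far more varied, and their diffraction need not even be pure point \cite{Bjorklund}.

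Cohen, Cohn, and Viazovska \cite{CCV} found the maximum in two dimensions, in the setting of point processes. Let $\Lambda_8$ be the $E_8$ root lattice and $\Lambda_{24}$ the Leech lattice, with minimal lengths $r_8=\sqrt2$ and $r_{24}=2$. The purpose of this paper is to give a simpler proof of their result:

\begin{theorem}[{\cite[Theorem~1.1]{CCV}}]\label{theorem:main}
Let $d\in\{8,24\}$. Every isometry-invariant, locally square-integrable point process $\eta$ of intensity~$1$ on $\R^d$ satisfies
\[
\stealth(\eta)\le r_d,
\]
and equality holds if and only if $\eta$ is the isometry-invariant $\Lambda_d$ process.
\end{theorem}

The proof in \cite{CCV} combines a linear programming bound in the style of Cohn and Elkies \cite{CE} with the auxiliary functions of Viazovska \cite{V} and of Cohn, Kumar, Miller, Radchenko, and Viazovska \cite{CKMRV}. Most of its difficulty lies in those functions. They are built from Fourier eigenfunctions given by contour integrals of quasimodular forms, and their signs and zeros are determined by five inequalities between such forms. These inequalities were first checked by computer; Romik \cite{Romik} later gave a direct proof for $d=8$, and Lee \cite{Lee} gave algebraic proofs in both dimensions.

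Our proof uses none of this material, and no theorem about sphere packing. Beyond textbook analysis and probability, it needs only classical properties of Jacobi's theta functions and the characterization of $\Lambda_8$ and $\Lambda_{24}$ among even unimodular lattices.

The idea is as follows. A point process has a theta function $A(\tau)$, which we compare with the theta series $\Theta(\tau)$ of $\Lambda_d$ on the hyperbolic triangle with vertices $0$, $1$, and $i\infty$. The pair correlations and the diffraction pattern are both positive measures. This bounds $A-\Theta$ on two sides of the triangle in terms of its values on the third side, across which it extends by reflection. For $d=8$, a stealth radius of at least $\sqrt2$ makes $(A-\Theta)/\theta_4^8$ bounded on the triangle, and the maximum principle then forces $A=\Theta$. For $d=24$ we divide by $\theta_2^8\theta_4^{16}$ and subtract an elementary term to account for pairs at distance at most $\sqrt2$. In both cases all squared distances turn out to be even, and one volume computation recovers the lattice.

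Several ingredients have precedents. Using positivity on both sides of Poisson summation is the basis of \cite{CE}. Our boundary inequalities come from $1-\cos\pi s\ge0$, which corresponds to the squared sine in Viazovska's formulas and to positivity of the double discontinuity in conformal field theory \cite{CaronHuot}. The closest work is that of Hartman, Maz\'a\v{c}, and Rastelli \cite{HMR}, who used the modular function $\lambda$ to relate sphere packing to functionals on a slit plane, and so recovered the functions of \cite{V,CKMRV}. Paulos \cite{Paulos} bounded conformal correlators on that plane by means of dispersion relations. These works construct explicit functionals, and we are not aware of an earlier argument that replaces the construction with the maximum principle. In the final step, the passage from even distances to an even lattice is from \cite[Lemma~8.2]{CE}, as it is in \cite{CCV}, and the use of band-limited sums for stealthy processes follows \cite{GL,Bjorklund}.

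Section~\ref{section:background} collects the definitions and classical facts, and Section~\ref{section:proof} proves Theorem~\ref{theorem:main}. Section~\ref{section:extensions} deduces the sphere packing theorems.

\section{Point processes and theta functions}
\label{section:background}

Throughout, $d\in\{8,24\}$, and we set
\[
a=r_d^2\in\{2,4\}\qquad\text{and}\qquad k=d/2=4a-4.
\]
We write $\HH$ for the open upper half-plane and $\overline{\HH}$ for its closure in $\C$. The Fourier transform is $\widehat f(\xi)=\int f(x)e^{-2\pi i\langle x,\xi\rangle}\,dx$.

\subsection{Pair correlations}

Let $\eta=\sum_j\delta_{X_j}$ be a point process on $\R^d$, where the particles $X_j$ may coincide. Assume that its law is translation invariant, and that $\E[\eta(U)]=\vol(U)$ and $\E[\eta(U)^2]<\infty$ for all bounded Borel sets $U$. In other words, $\eta$ is stationary, has intensity~$1$, and is locally square-integrable.

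We recall the standard second-order theory; see \cite[Chapter~8]{LP} and \cite[Section~8.2]{DVJ}. The \emph{reduced second factorial moment measure} $\alpha_\eta$ is the positive measure such that
\begin{equation}\label{eq:pairs}
\E\sum_{j\ne \ell}f(X_j,X_\ell)=\iint f(x,x+y)\,d\alpha_\eta(y)\,dx
\end{equation}
for all measurable $f\ge0$. It is even and tempered. The \emph{structure factor}, or Bartlett spectral measure, is the positive tempered measure $S_\eta$ given by
\begin{equation}\label{eq:structure}
\delta_0+S_\eta=(\delta_0+\alpha_\eta)^{\wedge}.
\end{equation}
For a Schwartz function $\varphi$, the sum $\sum_j\varphi(X_j)$ has mean $\int\varphi$ and variance
\begin{equation}\label{eq:variance}
\Var\sum_j\varphi(X_j)=\int|\widehat\varphi|^2\,dS_\eta.
\end{equation}

\begin{definition}
The \emph{stealth radius} $\stealth(\eta)$ is the supremum of all $r\ge0$ such that $S_\eta(\{\xi:|\xi|<r\})=0$.
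\end{definition}

For $\tau\in\HH$, the Fourier transform of $e^{\pi i\tau|x|^2}$ is $\tau^{-k}e^{-\pi i|\xi|^2/\tau}$, because $4$ divides $k$. By \eqref{eq:structure}, the functions
\[
A_\eta(\tau)=1+\int e^{\pi i\tau|x|^2}\,d\alpha_\eta(x)
\quad\text{and}\quad
B_\eta(\tau)=1+\int e^{\pi i\tau|\xi|^2}\,dS_\eta(\xi)
\]
therefore satisfy
\begin{equation}\label{eq:inversion}
A_\eta(-1/\tau)=\tau^kB_\eta(\tau).
\end{equation}

The \emph{isometry-invariant $\Lambda_d$ process} is $u(\Lambda_d+t)$, where $u\in O(d)$ and $t\in\R^d/\Lambda_d$ are independent and uniformly distributed. Since $\Lambda_d$ is self-dual, Poisson summation shows that for this process both $\alpha_\eta$ and $S_\eta$ equal the rotational average of $\sum_{v\in\Lambda_d\setminus\{0\}}\delta_v$. Thus its stealth radius is $r_d$, and both $A_\eta$ and $B_\eta$ equal
\[
\Theta(\tau)=\sum_{v\in\Lambda_d}e^{\pi i\tau|v|^2}.
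\]
In particular $\Theta(-1/\tau)=\tau^k\Theta(\tau)$. Also $\Theta(\tau+1)=\Theta(\tau)$, because $\Lambda_d$ is even.

\subsection{The modular function $\lambda$}

The following facts are classical; see \cite[Chapter~4, Section~4.1]{SPLAG} and \cite[Chapter~7, Section~3]{Ahlfors}. The functions
\[
\theta_2(\tau)=\sum_{j\in\Z}e^{\pi i(j+1/2)^2\tau},\quad
\theta_3(\tau)=\sum_{j\in\Z}e^{\pi ij^2\tau},\quad
\theta_4(\tau)=\sum_{j\in\Z}(-1)^je^{\pi ij^2\tau}
\]
have no zeros in $\HH$ and are positive on the imaginary axis. The shift $\tau\mapsto\tau+1$ fixes $\theta_2^8$ and exchanges $\theta_3^8$ with $\theta_4^8$. The operation $f\mapsto\tau^{-4}f(-1/\tau)$ fixes $\theta_3^8$ and exchanges $\theta_2^8$ with $\theta_4^8$. The function $\lambda=\theta_2^4/\theta_3^4=1-\theta_4^4/\theta_3^4$ satisfies
\[
\lambda(\tau\pm1)=\frac{\lambda(\tau)}{\lambda(\tau)-1}
\quad\text{and}\quad
\lambda(-1/\tau)=1-\lambda(\tau).
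\]
It is a power series in $e^{\pi i\tau}$ with leading term $16e^{\pi i\tau}$, so $e^{\pi i\tau}$ is a holomorphic function of $\lambda$ near $\lambda=0$. With $q=e^{2\pi i\tau}$, Jacobi's product formulas give
\begin{equation}\label{eq:products}
(\theta_2\theta_3\theta_4)^8=256q\prod_{j\ge1}(1-q^j)^{24}
\quad\text{and}\quad
\frac{\lambda^2}{1-\lambda}=256q\prod_{j\ge1}(1+q^j)^{24}.
\end{equation}
Finally, $\lambda$ maps the triangle
\[
T=\{\tau\in\HH:0\le\Re\tau\le1,\ |\tau-\tfrac12|\ge\tfrac12\}
\]
homeomorphically onto $\overline{\HH}\setminus\{0,1\}$, and conformally in the interior. The imaginary axis corresponds to $(0,1)$, and the vertices $i\infty,0,1$ correspond to $0,1,\infty$, in that order.

\section{Proof of the main theorem}
\label{section:proof}

The heart of the proof is that the relation \eqref{eq:inversion}, together with a gap of size $r_d$, determines the distribution of distances.

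\begin{theorem}\label{theorem:theta}
Let $\mu$ and $\nu$ be positive Borel measures on $[0,\infty)$ such that
\[
A(\tau)=1+\int e^{\pi i\tau s}\,d\mu(s)
\quad\text{and}\quad
B(\tau)=1+\int e^{\pi i\tau s}\,d\nu(s)
\]
converge absolutely on $\HH$. If $A(-1/\tau)=\tau^kB(\tau)$ and $\nu([0,a))=0$, then
\[
\mu=\nu=\sum_{v\in\Lambda_d\setminus\{0\}}\delta_{|v|^2}.
\]
\end{theorem}

We will deduce it from the following form of the maximum principle.

\begin{lemma}\label{lemma:maximum}
Let $G$ be continuous on $\overline{\HH}$, holomorphic on $\HH$, real on $[0,1]$, and $O(|z|^{1/2})$ as $z\to\infty$. Suppose that for all $0<x<1$,
\begin{align}
\Re G\big(x/(x-1)\big)&\le(1-x)^aG(x),\label{eq:left}\\
\Re G(1/x)&\le x^{a-2}G(x),\label{eq:right}
\end{align}
and, for some constant $C$,
\begin{equation}\label{eq:ends}
G(x)\ge G(0)-Cx\quad\text{and}\quad G(x)\ge G(1)-C(1-x).
\end{equation}
If $G(0)\ge0$, then $G$ vanishes identically.
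\end{lemma}

\begin{proof}
Let $M\ge0$ be the maximum of $G$ on $[0,1]$. As $x$ runs over $(0,1)$, the points $x/(x-1)$ and $1/x$ cover $\R\setminus[0,1]$, so \eqref{eq:left} and \eqref{eq:right} give $\Re G\le M$ on $\R$. The Phragm\'en--Lindel\"of principle for $e^G$ extends this bound to $\HH$. By Schwarz reflection, $u=M-\Re G$ is a nonnegative harmonic function on the slit plane $\C\setminus((-\infty,0]\cup[1,\infty))$. The map $w=\sqrt{z/(1-z)}$ takes this domain conformally onto the right half-plane, where Harnack's inequality yields
\[
u(x)\ge u(\tfrac12)\min(w,1/w)\ge u(\tfrac12)\sqrt{x(1-x)}\qquad(0<x<1).
\]
If $u(\frac12)>0$, then $u$ has no zero in $(0,1)$, and by \eqref{eq:ends} it has none at $0$ or $1$ either. That contradicts the choice of $M$. Hence $u(\frac12)=0$, so $u$ vanishes identically and $G=M$. Now \eqref{eq:left} forces $M=0$.
\end{proof}

We want to apply the lemma to $(A-\Theta)/W$, where $W=\theta_4^8$ if $d=8$ and $W=\theta_2^8\theta_4^{16}$ if $d=24$. To treat both cases together, write
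\[
W=\theta_2^{4a-8}\theta_4^{4a}\quad\text{and}\quad\widetilde W=\theta_4^{4a-8}\theta_2^{4a}.
\]
Then $W(-1/\tau)=\tau^k\widetilde W(\tau)$, and
\begin{equation}\label{eq:shift}
W(\tau+1)=\frac{W(\tau)}{(1-\lambda(\tau))^{a}},\qquad
\widetilde W(\tau-1)=\frac{\widetilde W(\tau)}{(1-\lambda(\tau))^{a-2}}.
\end{equation}

From now on we use the coordinate $z=\lambda(\tau)$ for $\tau\in T$. For $s\ge0$, let
\[
K_s(z)=e^{\pi i\tau s}/W(\tau).
\]
Comparing $\tau=it$ with $\tau=1+it$ shows that for $0<x<1$,
\begin{equation}\label{eq:phase}
K_s(x)>0\quad\text{and}\quad K_s\big(x/(x-1)\big)=e^{\pi is}(1-x)^aK_s(x).
\end{equation}
Thus $K_s$ satisfies \eqref{eq:left}, with equality when $s$ is an even integer. For $\Im\tau\ge1$ we also have
\begin{equation}\label{eq:decay}
K_s(z)=O\big(e^{-\pi(s+2-a)\Im\tau}\big),
\end{equation}
uniformly in $s$. So if $d=8$, every $K_s$ is bounded near $z=0$. If $d=24$, then $K_s$ is unbounded there for $s<2$. The next lemma, which is needed only in that dimension, removes the singularity while preserving both inequalities.

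\begin{lemma}\label{lemma:subtract}
Let $d=24$ and $0\le s\le2$. Let $n$ be $2$, $1$, or $0$ according as $s$ lies in $[0,\frac12)$, $[\frac12,\frac32)$, or $[\frac32,2]$, and let $p_s$ be the Taylor polynomial of degree $n$ of $(1-z)^{-1-s/2}$ at $0$. Taking $0\le\arg z\le\pi$, define
\[
P_s(z)=16^{-s}z^{s-2}p_s(z)\quad\text{and}\quad R_s=K_s-P_s.
\]
Then the following hold, with implied constants independent of $s$:
\begin{enumerate}
\item $P_s(z)=O(|z|^{1/2})$ as $z\to\infty$, and $-P_s$ satisfies \eqref{eq:right}.
\item $R_s$ is positive on $(0,1)$ and satisfies \eqref{eq:left} strictly.
\item $R_s(z)=O(|z|^s+|z|^{1/2})$ as $z\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The choice of $n$ ensures that
\[
|s+n-2|\le\tfrac12,\qquad(-1)^n\cos\pi s\ge0,\qquad 2-s-n\le s.
\]
The first of these gives the growth bound in (1). The leading coefficient $c$ of $p_s$ is at least $1$, and since $n\le2$ we have $x^np_s(1/x)-p_s(x)=(c-1)(1-x^n)\ge0$ for $0<x<1$. Hence
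\[
P_s(1/x)\ge16^{-s}x^{2-s-n}p_s(x)\ge16^{-s}x^sp_s(x)=x^2P_s(x),
\]
which proves (1).

Because $W=(1-z)^2(\theta_2\theta_3\theta_4)^8$, the formulas \eqref{eq:products} give
\[
K_s(z)=16^{-s}z^{s-2}(1-z)^{-1-s/2}Q_s,
\quad\text{where}\quad
Q_s=\prod_{j\ge1}\frac{(1+q^j)^{24-12s}}{(1-q^j)^{24}}.
\]
Writing $\varepsilon_s(z)=(1-z)^{-1-s/2}-p_s(z)$, we obtain
\begin{equation}\label{eq:remainder}
R_s(z)=(1-Q_s^{-1})K_s(z)+16^{-s}z^{s-2}\varepsilon_s(z).
\end{equation}
The product $Q_s$ takes the same value at $\tau=it$ and $\tau=1+it$, and this value is at least $1$. By \eqref{eq:phase}, the first term in \eqref{eq:remainder} is therefore nonnegative on $(0,1)$ and satisfies \eqref{eq:left}. All derivatives of $(1-z)^{-1-s/2}$ are positive for real $z<1$, so by Taylor's theorem $\varepsilon_s(z)$ has the sign of $z^{n+1}$ there. The second term is thus positive on $(0,1)$, while for $z<0$ its real part is
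\[
16^{-s}|z|^{s-2}\cos(\pi s)\,\varepsilon_s(z)\le0.
\]
This proves (2). Finally, (3) follows from \eqref{eq:remainder}, because $Q_s-1=O(|z|^2)$ and $\varepsilon_s(z)=O(|z|^{n+1})$ as $z\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:theta}]
If $d=8$ or $s>2$, put $P_s=0$ and $R_s=K_s$. Define
\[
F(z)=\frac{A(\tau)-\Theta(\tau)}{W(\tau)}
\quad\text{and}\quad
G(z)=F(z)-\int P_s(z)\,d\mu(s),
\]
so that $G=F$ when $d=8$. Since $\mu([0,2])$ is finite, $G$ is continuous on $\overline{\HH}\setminus\{0,1\}$, holomorphic on $\HH$, and real on $(0,1)$. Expanding $A$ and $\Theta$ gives
\begin{equation}\label{eq:direct}
G=\int R_s\,d\mu(s)-\sum_{v\in\Lambda_d\setminus\{0\}}K_{|v|^2},
\end{equation}
and the substitution $\sigma=-1/\tau$ gives
\begin{equation}\label{eq:dual}
F(z)=\frac{B(\sigma)-\Theta(\sigma)}{\widetilde W(\sigma)},\qquad z=1-\lambda(\sigma).
\end{equation}
We check the remaining hypotheses of Lemma~\ref{lemma:maximum}.

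\smallskip
\emph{The two inequalities.}
In \eqref{eq:direct}, each $R_s$ satisfies \eqref{eq:left}, and each $K_{|v|^2}$ satisfies it with equality. Hence $G$ satisfies \eqref{eq:left}. Next let $x=1-\lambda(it)$, so that $\sigma=it$ and $\sigma=it-1$ correspond to $z=x$ and $z=1/x$. Positivity of $\nu$ and periodicity of $\Theta$ imply
\[
\Re\,(B-\Theta)(it-1)\le(B-\Theta)(it),
\]
and $\widetilde W(it-1)=x^{2-a}\widetilde W(it)>0$ by \eqref{eq:shift}. Thus $F$ satisfies \eqref{eq:right}, and by Lemma~\ref{lemma:subtract}(1) so does $G$.

\smallskip
\emph{The point $z=\infty$.}
Write $\tau=1-1/\rho$. Then $\rho\in T$ and $\Im\rho\to\infty$, so $t=\Im\tau$ is asymptotic to $1/|\rho|$. We have
\[
|A(\tau)|\le A(it)=t^{-k}B(i/t)=O(|\rho|^k),
\]
and likewise $\Theta(\tau)=O(|\rho|^k)$. On the other hand,
\[
W(\tau)=\rho^k\,\theta_4(\rho)^{4a-8}\,\theta_3(\rho)^{4a}\sim\rho^k.
\]
Therefore $F$ is bounded, and $G(z)=O(|z|^{1/2})$ by Lemma~\ref{lemma:subtract}(1).

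\smallskip
\emph{The point $z=1$.}
Here $\Im\sigma\to\infty$ in \eqref{eq:dual}, with $1-z\sim16e^{\pi i\sigma}$ and $\widetilde W(\sigma)=16^ae^{\pi ia\sigma}(1+O(|1-z|))$. Let $N$ be the number of vectors of length $r_d$ in $\Lambda_d$. Because $\nu([0,a))=0$, we get
\[
16^aF(z)=\int_{[a,\infty)}e^{\pi i\sigma(s-a)}\,d\nu(s)-N+O(|1-z|).
\]
The integral tends to $\nu(\{a\})$ by dominated convergence, and it is at least $\nu(\{a\})$ when $\sigma$ is imaginary. Hence $F$ extends continuously to $z=1$, and $F(x)\ge F(1)-O(1-x)$ for $x\in(0,1)$ near $1$. The same holds for $G$, since $\int P_s\,d\mu(s)$ is holomorphic near $1$.

\smallskip
\emph{The point $z=0$.}
By \eqref{eq:decay}, the sum over $v$ in \eqref{eq:direct} is $O(|z|^2)$. By \eqref{eq:decay} and Lemma~\ref{lemma:subtract}(3), $R_s(z)\to0$ for each $s>0$, and dominated convergence applies to the integral over $s>0$. The function $R_0$ is meromorphic at $z=0$ and bounded, so it is holomorphic there. Thus $G$ extends continuously, with $G(0)=\mu(\{0\})R_0(0)$. Every $R_s$ is positive on $(0,1)$, and so $G(0)\ge0$ and
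\[
G(x)\ge\mu(\{0\})R_0(x)-O(x^2)\ge G(0)-O(x)
\]
for small $x>0$. Together with the previous step and continuity, this gives \eqref{eq:ends}.

\smallskip
Lemma~\ref{lemma:maximum} now shows that $G=0$, and in particular equality holds in \eqref{eq:left}. If $d=24$, then \eqref{eq:direct} and the strict inequality in Lemma~\ref{lemma:subtract}(2) force $\mu([0,2])=0$. In both dimensions we conclude that $F=G=0$, and hence $A=B=\Theta$. A measure is determined by its Laplace transform, so the theorem follows.
\end{proof}

It remains to pass from the distances to the process itself.

\begin{lemma}\label{lemma:lattice}
Let $\eta$ be as in Theorem~\ref{theorem:main}. If $\stealth(\eta)>0$ and $\alpha_\eta$ is concentrated on the vectors with squared length in $\{a,a+2,a+4,\dots\}$, then $\eta$ is the isometry-invariant $\Lambda_d$ process.
\end{lemma}

\begin{proof}
Choose a Schwartz function $h$ with $\int|h|^2=1$ whose Fourier transform is supported in $\{|\xi|<\stealth(\eta)/2\}$, and let $g=|h|^2$. Then $g$ is real analytic and hence positive almost everywhere, and $\widehat g$ vanishes $S_\eta$-almost everywhere. By \eqref{eq:variance} and Fubini's theorem, almost surely
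\begin{equation}\label{eq:tiling}
\sum_jg(y-X_j)=1\quad\text{for almost all $y\in\R^d$}.
\end{equation}
By \eqref{eq:pairs}, almost surely $|X_j-X_\ell|^2\in\{a,a+2,\dots\}$ for all $j\ne\ell$.

Fix a sample with both properties. It is a nonempty set $X$ without multiplicities, and after translating it we may assume $0\in X$. The identity $2\langle x,y\rangle=|x|^2+|y|^2-|x-y|^2$ shows that inner products in $X$ are integers. Thus $X$ generates an even lattice $L$, possibly of rank less than $d$. Let $D$ be a measurable fundamental domain for $\R^d/L$. Then $\vol(D)$ is either infinite or the square root of a positive integer, so integrating \eqref{eq:tiling} over $D$ gives
\[
1\le\vol(D)=\sum_{x\in X}\int_{D-x}g\le\sum_{x\in L}\int_{D-x}g=1.
\]
Every term in the last sum is positive. It follows that $X=L$ and that $L$ is unimodular of rank $d$, with minimal length at least $r_d$. Up to isometry, $\Lambda_d$ is the only even unimodular lattice with these properties \cite[Proposition~2.5 and Theorem~4.1]{Ebeling}. So $\eta$ is almost surely an isometric copy of $\Lambda_d$.

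To identify its law, let $\phi$ be a bounded measurable function of a configuration, and let $c_\phi$ be its expectation under the $\Lambda_d$ process. Let $M_r(X)$ be the average of $\phi(u(X+t))$ over $u\in O(d)$ and $|t|\le r$. If $X$ is isometric to $\Lambda_d$, then the average over $u$ is a periodic function of $t$ with mean $c_\phi$, so $M_r(X)\to c_\phi$ as $r\to\infty$. By invariance and bounded convergence, $\E[\phi(\eta)]=\E[M_r(\eta)]\to c_\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Suppose $\stealth(\eta)\ge r_d$, and let $\mu$ and $\nu$ be the images of $\alpha_\eta$ and $S_\eta$ under $x\mapsto|x|^2$. Then $\nu([0,a))=0$, so Theorem~\ref{theorem:theta} applies by \eqref{eq:inversion}. It shows that $\nu(\{a\})>0$, and hence $\stealth(\eta)=r_d$. It also shows that $\mu$ is concentrated on $\{a,a+2,\dots\}$, so $\eta$ is the isometry-invariant $\Lambda_d$ process by Lemma~\ref{lemma:lattice}. Conversely, we saw in Section~\ref{section:background} that this process has stealth radius $r_d$.
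\end{proof}

\section{Extension to sphere packing}
\label{section:extensions}

Because $k$ is even, the relation $A(-1/\tau)=\tau^kB(\tau)$ is symmetric in $A$ and $B$. We may therefore place the gap in physical space instead, which recovers the density theorems of \cite{V} and \cite{CKMRV}.

\begin{corollary}
For $d\in\{8,24\}$, no sphere packing in $\R^d$ is denser than the $\Lambda_d$ packing.
\end{corollary}

\begin{proof}
Otherwise some periodic packing is denser, since periodic packings approach the optimal density \cite[Appendix~A]{CE}. Scale it to have one center per unit volume, so that its minimal distance exceeds $r_d$. A uniformly random translate of its set of centers is a stationary process $\eta$ with $\alpha_\eta(\{|x|\le r_d\})=0$. Theorem~\ref{theorem:theta}, applied with $A=B_\eta$ and $B=A_\eta$, gives $\alpha_\eta(\{|x|=r_d\})>0$, a contradiction.
\end{proof}

The method does not construct the optimal auxiliary functions, and we make no claim about their other applications.

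\section*{Use of artificial intelligence}

This paper, including its proofs, was produced by an AI model. No step relies on a computer calculation.

\begin{thebibliography}{99}

\bibitem{Ahlfors}
L.~V.~Ahlfors, \emph{Complex analysis}, third edition, McGraw-Hill, 1979.

\bibitem{Bjorklund}
M.~Bj\"orklund, \emph{Stealthy point processes and lattice induction}, preprint, 2026, arXiv:2607.25616.

\bibitem{CaronHuot}
S.~Caron-Huot, \emph{Analyticity in spin in conformal theories}, J. High Energy Phys. (2017), no.~9, 078.

\bibitem{CCV}
A.~Cohen, H.~Cohn, and M.~Viazovska, \emph{The stealthiest particle configurations in $8$ and $24$ dimensions}, preprint, 2026, arXiv:2609.03121.

\bibitem{CE}
H.~Cohn and N.~Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. (2) \textbf{157} (2003), 689--714.

\bibitem{CKMRV}
H.~Cohn, A.~Kumar, S.~D.~Miller, D.~Radchenko, and M.~Viazovska, \emph{The sphere packing problem in dimension $24$}, Ann. of Math. (2) \textbf{185} (2017), 1017--1033.

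\bibitem{SPLAG}
J.~H.~Conway and N.~J.~A.~Sloane, \emph{Sphere packings, lattices and groups}, third edition, Springer, 1999.

\bibitem{DVJ}
D.~J.~Daley and D.~Vere-Jones, \emph{An introduction to the theory of point processes}, Vol.~I, second edition, Springer, 2003.

\bibitem{Ebeling}
W.~Ebeling, \emph{Lattices and codes}, third edition, Springer Spektrum, 2013.

\bibitem{GL}
S.~Ghosh and J.~L.~Lebowitz, \emph{Generalized stealthy hyperuniform processes: maximal rigidity and the bounded holes conjecture}, Comm. Math. Phys. \textbf{363} (2018), 97--110.

\bibitem{HMR}
T.~Hartman, D.~Maz\'a\v{c}, and L.~Rastelli, \emph{Sphere packing and quantum gravity}, J. High Energy Phys. (2019), no.~12, 048.

\bibitem{LP}
G.~Last and M.~Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2018.

\bibitem{Lee}
S.~Lee, \emph{Algebraic proof of modular form inequalities for optimal sphere packings}, arXiv:2406.14659.

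\bibitem{Paulos}
M.~F.~Paulos, \emph{Dispersion relations and exact bounds on CFT correlators}, arXiv:2012.10454.

\bibitem{Romik}
D.~Romik, \emph{On Viazovska's modular form inequalities}, Proc. Natl. Acad. Sci. USA \textbf{120} (2023), e2304891120.

\bibitem{TZS}
S.~Torquato, G.~Zhang, and F.~H.~Stillinger, \emph{Ensemble theory for stealthy hyperuniform disordered ground states}, Phys. Rev. X \textbf{5} (2015), 021020.

\bibitem{V}
M.~S.~Viazovska, \emph{The sphere packing problem in dimension $8$}, Ann. of Math. (2) \textbf{185} (2017), 991--1015.

\end{thebibliography}

\end{document}
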